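\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\cal E}}
\def\H{{\cal H}}
\def\U{{\cal U}}
\def\OO{{\cal O}}
\def\SS{{\cal S}}
\def\ps{\partial_\sigma}
\def\px{\partial_\xi}
\def\p{{\bar p}}
\def\la{\langle}
\def\ra{\rangle}
\def\fin{\hfill\rule{2.5mm}{2.5mm}\medskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{cl}[lem]{Claim}
\newtheorem{defi}[lem]{Definition}
\newtheorem{theor}{Theorem}
\newtheorem{coro}[theor]{Corollary}

\title{\bf The singular part of the solution at a characteristic blow-up point for a semilinear wave equation in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\bf Abstract}: At a characteristic blow-up point, a solution of $\partial_t^2u=\partial_x^2u+|u|^{p-1}u$ is known to behave like a sum of $k\ge 2$ solitons, with an error which is small only in comparison with $(T-t)^{-2/(p-1)}$. We determine the solution up to an error which tends to zero in the original variables, uniformly in the backward light cone. For every $p>1$ and $k\ge 2$, this takes exactly $k\lceil \frac 2{p-1}\rceil$ real parameters, and all their values occur. The parameters come from a classification of the difference of two solutions, with explicit profiles and rates.}

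\section{Introduction}
\subsection{Known results}

This paper deals with real-valued solutions of
\begin{equation}\label{equ}
\partial_t^2u=\partial_x^2u+f(u),\qquad f(u)=|u|^{p-1}u,\qquad x\in\R,\quad p>1,
\end{equation}
with initial data in ${\rm H}^1_{\rm loc,u}\times{\rm L}^2_{\rm loc,u}$. Throughout, $\alpha=\frac2{p-1}$. A blow-up solution is defined below a $1$-Lipschitz graph $t=T(x)$. A point $x_0$ is non characteristic if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$. The other points are called characteristic and form the set $\SS$. The similarity variables at $x_0$ are
\[
w_{x_0}(y,s)=(T(x_0)-t)^{\alpha}u(x,t),\qquad y=\frac{x-x_0}{T(x_0)-t}\in(-1,1),\qquad s=-\log(T(x_0)-t).
\]
In these variables, the energy space $\H$ and the solitons are given by
\[
\|q\|_\H^2=\int_{-1}^1\big(q_1^2+(1-y^2)q_1'^2+q_2^2\big)(1-y^2)^\alpha dy,\qquad
\kappa(d,y)=\kappa_0\frac{(1-d^2)^{\alpha/2}}{(1+dy)^\alpha},
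\]
where $|d|<1$ and $\kappa_0^{p-1}=\alpha(\alpha+1)$. For $k\ge2$, let $e_i=(-1)^{i+1}$ and define $\bar\zeta(s)\in\R^k$ by
\begin{equation}\label{zbar}
\sum_{i=1}^k\bar\zeta_i(s)=0,\qquad \alpha c_1e^{-\alpha(\bar\zeta_{i+1}(s)-\bar\zeta_i(s))}=\frac{i(k-i)}{2s}\quad(1\le i<k),
\end{equation}
where $c_1=c_1(p)>0$ is the constant in the Toda system of Merle and Zaag \cite{MZ12}. We shall use the following results.

\medskip

{\it (i) {\rm(\cite[Corollary 4]{MZ07}, \cite{MZ08})} If $x_0\notin\SS$, then $(w_{x_0},\partial_sw_{x_0})\to\pm(\kappa(d),0)$ in $\H$ for some $|d|<1$.

(ii) {\rm(Merle and Zaag \cite[Theorem 6]{MZ12}, refined by C\^ote and Zaag \cite[Theorem 1]{CZ})} If $x_0\in\SS$, there are an integer $k=k(x_0)\ge2$, a sign $e^*=\pm1$ and a center $\zeta_0\in\R$ such that, as $s\to\infty$,
\begin{equation}\label{old}
\Big\|(w_{x_0},\partial_sw_{x_0})(s)-e^*\sum_{i=1}^ke_i\big(\kappa(d_i(s)),0\big)\Big\|_\H\to0,\qquad d_i(s)=-\tanh(\bar\zeta_i(s)+\zeta_0).
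\end{equation}

(iii) {\rm(\cite[Proposition 8]{MZ12})} If $x_0\in\SS$, then $T(x)>T(x_0)-|x-x_0|$ for $x\ne x_0$ close to $x_0$.

(iv) {\rm(\cite[Theorem 2]{CZ})} Every $k\ge2$ and every $\zeta_0\in\R$ occur in \eqref{old}.

(v) {\rm(\cite[Lemma 2.2]{MZ07})} For $q\in\H$, $\sup_{|y|<1}(1-y^2)^{\alpha/2}|q_1(y)|\le C\|q\|_\H$.}

\medskip

Merle and Zaag later proved that characteristic points are isolated \cite{MZ12b}, and Azaiez, Jendrej and Zaag extended \eqref{old} to complex-valued solutions \cite{AJZ}; see \cite{Z26} for a recent survey. To our knowledge, \eqref{old} is the most accurate description available, apart from a gain of a power of $s$ contained in the estimates of \cite{MZ12}. In the original variables, the error bound is therefore still of size $(T(x_0)-t)^{-\alpha}$, up to a logarithm.

\subsection{The solution up to a vanishing error}

Fix $k\ge2$. Let $\U_k$ be the set of functions $U(x,t)=e^*u(x_0+x,T(x_0)+t)$, where $u$ is a blow-up solution, $x_0\in\SS$, $k(x_0)=k$ and $e^*$ is the sign in \eqref{old}. We look at them in the cone $\{|x|\le -t\}$, for small $t<0$; by (iii) they are defined up to the sides of this cone. Put
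\[
m=\Big\lceil\frac2{p-1}\Big\rceil .
\]
Our main result says that the singularity has exactly $km$ degrees of freedom.

\begin{theor}[The singular part at a characteristic point]\label{th1}
Let $p>1$ and $k\ge2$. There is a family $(U_\beta)_{\beta\in\R^{km}}$ in $\U_k$ with the following properties.\\
(i) For any blow-up solution $u$ of \eqref{equ} and any $x_0\in\SS$ with $k(x_0)=k$, there is $\beta\in\R^{km}$ such that for every $R>0$, as $t\to T(x_0)$,
\begin{equation}\label{new}
\sup_{|x-x_0|\le T(x_0)-t}\big|u(x,t)-e^*U_\beta(x-x_0,t-T(x_0))\big|=O\big(|\log(T(x_0)-t)|^{-R}\big).
\end{equation}
(ii) If $\beta\neq\beta'$, then $U_\beta-U_{\beta'}$ is unbounded near the vertex of the cone. In particular, $\beta$ is unique in (i).
\end{theor}
{\bf Remark}: There are $k$ parameters if $p\ge3$, $2k$ if $2\le p<3$, and so on. The first one is $\zeta_0$. Each of the others is the coefficient of one of the singular terms listed in Theorem \ref{th3} below.

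\medskip

The first $k$ parameters are enough to make the convergence in \eqref{old} exponential, in a stronger norm. For $\beta\in\R^k$, let $w^\beta$ denote $U_{(\beta,0,\dots,0)}$ in similarity variables.

\begin{coro}[Exponential convergence in similarity variables]\label{cor2}
If $x_0\in\SS$ and $k(x_0)=k$, there is a unique $\beta\in\R^k$ such that for all $\mu<\min(1,\frac2{p-1})$,
\[
\big\|(w_{x_0},\partial_sw_{x_0})(s)-e^*(w^\beta,\partial_sw^\beta)(s)\big\|_{H^1\times L^2(-1,1)}=O(e^{-\mu s}).
\]
When $p<3$, there are solutions for which this fails for every $\mu>1$.
\end{coro}

\subsection{Classification of the difference of two solutions}

Inside the cone we use the hyperbolic variables
\begin{equation}\label{hyp}
t=-e^{-\sigma}\cosh\xi,\qquad x=e^{-\sigma}\sinh\xi .
\end{equation}
Let $Q=\kappa_0\cosh^{-\alpha}$, so that $Q''-\alpha^2Q+Q^p=0$, and let $V_0=f'(Q)=(\alpha+1)(\alpha+2)\cosh^{-2}$. This is a P\"oschl--Teller potential (see \cite[\S23]{LL}). The negative spectrum of $-\px^2-V_0$ consists of the simple eigenvalues $-\nu_n^2$, where
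\[
\nu_n=\alpha+1-n,\qquad 0\le n\le m .
\]
The eigenfunction $\phi_n$ has parity $(-1)^n$. We normalize it by $\|\phi_n\|_{L^2}=1$ and $\phi_n(\xi)=a_ne^{-\nu_n\xi}(1+O(e^{-2\xi}))$ as $\xi\to+\infty$, with $a_n>0$. In particular, $\phi_1=-Q'/\|Q'\|_{L^2}$. We put $\theta_n=\nu_n/\alpha$.

For $1\le n\le m$, let $J_n$ be the symmetric tridiagonal $k\times k$ matrix with
\[
(J_n)_{i,i+1}=(-1)^na_n^2\Big(\frac{i(k-i)}{2a_1^2}\Big)^{\theta_n},\qquad
(J_n)_{i,i}=\begin{cases}-\frac{(i-1)(k-i+1)+i(k-i)}2&\mbox{if }n=1,\\ 0&\mbox{if }n\ge2.\end{cases}
\]
Its eigenvalues $\lambda_{n,1}>\dots>\lambda_{n,k}$ are simple, since the entries $(J_n)_{i,i+1}$ are nonzero. We fix unit eigenvectors $E^{n,j}$ and define the profiles
\[
\Psi_{n,j}(\sigma,\xi)=\sum_{i=1}^kE^{n,j}_i\,\phi_n(\xi-\bar\zeta_i(\sigma)-\zeta_0),\qquad1\le n\le m,\quad1\le j\le k .
\]

\begin{theor}[The difference of two solutions]\label{th3}
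Let $U\in\U_k$ have center $\zeta_0$. There are positive functions $A_{n,j}(\sigma)$, with
\begin{equation}\label{rates}
A_{1,j}=e^{\alpha\sigma}\sigma^{-\frac{j(j-1)}2},\qquad
\log A_{n,j}=\nu_n\sigma+(\lambda_{n,j}+o(1))\frac{\sigma^{1-\theta_n}}{1-\theta_n}\quad(2\le n\le m),
\end{equation}
such that any $\tilde U\in\U_k$ with center $\zeta_0$ satisfies exactly one of the following.\\
(i) For every $R>0$, $\sup_{|x|\le-t}|\tilde U-U|=O(|\log|t||^{-R})$ as $t\to0$.\\
(ii) There are $(n,j)\ne(1,1)$ and $\beta\in\R\setminus\{0\}$ such that
\begin{equation}\label{type}
\tilde U-U=A_{n,j}(\sigma)\big(\beta\,\Psi_{n,j}(\sigma,\xi)+o(1)\big)\quad\mbox{as }\sigma\to\infty,
\end{equation}
uniformly in a neighborhood of the vertex in the cone. We then say that $\tilde U-U$ has type $(n,j)$.\\
Conversely, every $(n,j)\ne(1,1)$ and every $\beta\neq0$ occur for some $\tilde U$. The functions $A_{n,j}$ are the same for two solutions with center $\zeta_0$ whose difference has none of the types $(1,j)$.
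\end{theor}
{\bf Remark}: The missing pair $(1,1)$ corresponds to Lorentz transforms, which shift $\zeta_0$. The level $n=0$ corresponds to a change of blow-up time for each soliton and gives no parameter.\\
{\bf Remark}: The profiles $U_\beta$ are exact solutions and are not explicit. We do not prove that they depend continuously on $\beta$, nor that the rate in \eqref{new} is optimal. All statements concern the closed light cone only.

\medskip

The idea of getting past the logarithmic scales by comparing two exact solutions is due to Fermanian Kammerer and Zaag \cite{FZ} and to Nguyen and Zaag \cite{NZ}. For the semilinear heat equation with $p\ge3$, they obtained a finite-dimensional family of profiles which is accurate up to a vanishing error. In the variables \eqref{hyp}, equation \eqref{equ} becomes a damped Klein--Gordon equation. Multi-solitons for such equations were studied by C\^ote, Martel and Yuan \cite{CMY}, and differences of solutions near $2$-solitons by Ishizuka and Nakanishi \cite{IN}. Our modulation is the usual one, as in \cite{MZ12,CMY}. The spectrum of $J_1$ appears in \cite{CZ}, and the topological argument of Section \ref{sec4} is of the kind used in \cite{BK,CZ}. The specific difficulty of \eqref{new} is that bounded errors lie on the continuous spectrum, where there is no spectral gap, and the potential moves with the non integrable speed $1/\sigma$. We show that waves leave the region between the solitons much faster than the solitons move. When $\alpha$ is an integer there is also a zero energy resonance, and it is damped because the signs of the solitons alternate.

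\medskip

In Section \ref{sec2} we reduce the results to three propositions. Section \ref{sec3} contains the linear estimates. The three propositions are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{Formulation in hyperbolic variables}\label{sec2}

We write $\|\cdot\|$ for the norm of $\E=H^1\times L^2(\R)$, $\la\cdot,\cdot\ra$ for the scalar product of $L^2(\R)$, and $\p=\min(p,2)$. For $\zeta\in\R^k$ and $1\le i\le k$, the functions $Q_i$, $V_i$, $\phi_{n,i}$ are $Q$, $V_0$, $\phi_n$ translated by $\zeta_i$, and
\[
K_\zeta=\sum_ie_iQ_i,\qquad W_\zeta=\sum_iV_i,\qquad \zeta^*(\sigma)=(\bar\zeta_i(\sigma)+\zeta_0)_{1\le i\le k}.
\]
All estimates are for $\sigma$ large. The constants $C$ may depend on the solutions. The exponent $\delta>0$ depends only on $p$ and may decrease from line to line.

\subsection{Multi-solitons}

Let $x_\pm=-t\mp x=e^{-(\sigma\pm\xi)}$ and $D_\pm=\ps\pm\px=-2x_\pm\partial_{x_\pm}$. In the cone, \eqref{equ} reads $D_+D_-u=e^{-2\sigma}f(u)$, and $v=e^{-\alpha\sigma}u$ satisfies
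\begin{equation}\label{kg}
\ps^2v+2\alpha\ps v=\px^2v-\alpha^2v+f(v).
\end{equation}
Note that $s=-\log|t|=\sigma-|\xi|+O(1)$. In order to work on the whole line $\xi\in\R$, we cut off the solution away from the vertex.

\begin{defi}\label{def}
A function $u$ on $[\sigma_0,\infty)\times\R$ is a multi-soliton with center $\zeta_0$ if, for some $B>0$:\\
(a) $(u,\ps u)\in C([\sigma_0,\infty),\E)$, $u=0$ for $|\xi|\ge\sigma+B$, and $D_+D_-u=e^{-2\sigma}f(u)+S$;\\
(b) $S\in C([\sigma_0,\infty),L^2)$, $S=0$ for $|\sigma-|\xi||\ge B$, and $|S|\le G(\sigma+|\xi|)$ with $\int^\infty e^\tau G(\tau)^2d\tau<\infty$;\\
(c) $v=e^{-\alpha\sigma}u$ satisfies $\|v(\sigma)-K_{\zeta^*(\sigma)}\|_{L^\infty}\to0$.
\end{defi}
By (b), $\|S(\sigma)\|_{L^1}+\|S(\sigma)\|_{L^2}\le Ce^{-\sigma}$. We put $\ell(\sigma)=(\log\sigma)^2$, so that the solitons lie well inside $\{|\xi|\le\ell(\sigma)\}$.

\begin{lem}[The outer region]\label{lemout}
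Let $z$ be a multi-soliton or the difference of two. Then
\begin{equation}\label{eqz}
D_+D_-z=Vz+S,\qquad0\le V\le C\min(1,\sigma^Ce^{-|\xi|}),
\end{equation}
with $S$ as in (b). Let $X(\sigma)=\sup_{|\xi|\le\ell(\sigma)}|z(\sigma,\xi)|$ and $N(\tau)=1+\sup_{\sigma-|\xi|\le\tau}|z(\sigma,\xi)|$. For large $\tau$,
\begin{equation}\label{NX}
N(\tau)\le C+2\sup_{\sigma\le\tau+2\ell(\tau)}X(\sigma).
\end{equation}
Moreover, almost everywhere in the region where $\sigma\pm\xi$ is large,
\begin{equation}\label{ray}
|D_\pm z(\sigma,\xi)|\le CG(\sigma\pm\xi)+\int_0^{\sigma-\sigma_0}|Vz|(\sigma-r,\xi\pm r)\,dr .
\end{equation}
\end{lem}
{\it Proof}: Let $\Delta(P)$ be the backward triangle of dependence of $P=(\sigma,\xi)$, down to time $\sigma_0$. Duhamel's formula for a multi-soliton reads $u(P)=O(1)+\frac12\iint_{\Delta(P)}|v|^{p-1}u$. Let $\omega=\sigma^ke^{-\alpha|\xi|/2}$. By (c), for any $\epsilon>0$ we have $|v|^p\le\epsilon|v|+C_\epsilon\omega$. On $\Delta(P)$, $\omega(\sigma',\xi')\le\omega(P)e^{\alpha(\sigma-\sigma')/2}$. Hence the supremum $Y$ of $|v|/\omega$ over a bounded time interval, which is finite by (a), satisfies $Y\le C\epsilon Y+C_\epsilon'$. Thus $|v|\le C\omega$. This gives \eqref{eqz}, with $V=|v|^{p-1}$ or $V=\int_0^1f'(v+r(\tilde v-v))dr$.

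Enlarge $\sigma_0$ so that $|\ell'|\le\frac12$ and $\iint_{|\xi|\ge\ell(\sigma)}V\le1$. If $P$ has $\xi>\ell(\sigma)$, follow the line $\sigma-\xi=$ const backward to the point $P'$ where $\xi=\ell(\sigma)$ or $\sigma=\sigma_0$. Then $z(P)-z(P')=O(1)+\frac12\iint_{\Delta(P)\setminus\Delta(P')}Vz$. The domain of integration lies in $\{\xi\ge\ell(\sigma)\}$, and $\sigma$ and $\sigma-\xi$ are not larger there than at $P$. The case $\xi<-\ell(\sigma)$ is symmetric. Taking suprema, first over bounded times, we get \eqref{NX}. Finally, \eqref{ray} follows by integrating \eqref{eqz} along the line $\sigma\pm\xi=$ const, which starts outside the support of $z$ and crosses that of $S$ during a time at most $B$.\fin

\begin{lem}[Multi-solitons and characteristic points]\label{lemcorr}
Near the vertex of the cone, every element of $\U_k$ coincides with a multi-soliton having the same center, and conversely.
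\end{lem}
{\it Proof}: If $y=\tanh\xi$, then $v=(1-y^2)^{\alpha/2}w$ and $(1-y^2)^{\alpha/2}\kappa(-\tanh\zeta,y)=Q(\xi-\zeta)$. Moreover, $K_{\zeta^*(s)}(\xi)-K_{\zeta^*(\sigma)}(\xi)\to0$ uniformly as $s\to\infty$. Indeed, $\zeta^*(s)-\zeta^*(\sigma)=O(s^{-1/2})$ if $|\xi|\le\sqrt s$, and both terms are small otherwise. We also use d'Alembert's formula in a square $0<x_\pm\le r$:
\begin{equation}\label{dal}
U(x_+,x_-)=U(x_+,r)+U(r,x_-)-U(r,r)+\frac14\int_{x_+}^r\int_{x_-}^rf(U).
\end{equation}

Let $U\in\U_k$ and let $r$ be small. By (iii), $U$ is bounded in the square away from the vertex, and $U(\cdot,r)$, $U(r,\cdot)\in H^1(0,r)$. Put $u=\chi(x_+)\chi(x_-)U$, where $\chi$ is smooth, equal to $1$ on $[0,r/2]$ and to $0$ beyond $r$. The resulting source $S$ is supported in $\{r/2\le\max x_\pm\le r\}$. For $\xi>0$ and $\sigma$ large, \eqref{dal} gives $|S|\le Cx_+(1+|\partial_{x_+}U(x_+,r)|)$, and symmetrically for $\xi<0$. This is (b). Property (c) follows from (ii), (v) and the first paragraph.

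Conversely, a multi-soliton $u$ solves \eqref{equ} in a small square and is bounded there away from the vertex, by \eqref{NX}. On the side $x_-=r$, \eqref{ray} gives $x_+|\partial_{x_+}u|\le CG(-\log x_+)+Cx_+$ for small $x_+$. So $u(\cdot,r)\in H^1(0,r)$, and likewise $u(r,\cdot)$. By \eqref{dal}, $(u,\partial_tu)\in H^1\times L^2(-r/2,r/2)$ at time $t=-r/2$. Extend these data to $\R$ with compact support. The corresponding solution equals $u$ in the open cone, and it blows up at the vertex since $u$ is unbounded. Comparing (c) with (i), (ii) and (v), we see that the vertex is characteristic, with $k$ solitons, sign $+1$ and center $\zeta_0$.\fin

\subsection{Reduction to three propositions}

In the next three statements, $u$ and $\tilde u$ are multi-solitons with the same center, $z=\tilde u-u$ and $Z=(z,\ps z)$. Types are defined as in \eqref{type}, uniformly in $\xi\in\R$. We call $u$ and $\tilde u$ {\it equivalent} if $\|Z(\sigma)\|=O(e^{\gamma\sigma})$ for some $\gamma<\alpha$.

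\begin{prop}[The first level]\label{pA}
Either $u$ and $\tilde u$ are equivalent, or $z$ has type $(1,j)$ for some $j\ge2$. Given $u$, each of these types occurs with each coefficient $\beta\ne0$.
\end{prop}

\begin{prop}[The other levels]\label{pB}
To each equivalence class one can attach functions $A_{n,j}$, $2\le n\le m$, satisfying \eqref{rates}, with the following property. If $u$ and $\tilde u$ belong to the class, then either $z$ has type $(n,j)$ for some $n\ge2$, or
\begin{equation}\label{subexp}
\|Z(\sigma)\|=O(e^{\gamma\sigma})\mbox{ for every }\gamma>0 .
\end{equation}
Given $u$ in the class, each of these types occurs with each coefficient $\beta\ne0$.
\end{prop}

\begin{prop}[The remainder]\label{pC}
If \eqref{subexp} holds, then for every $R>0$, $|z|=O((\sigma-|\xi|)^{-R})$ uniformly as $\sigma-|\xi|\to\infty$.
\end{prop}

{\it Proof of Theorem \ref{th3}}: Number the pairs by $l=(n-1)k+j$. By \eqref{rates}, $A_l\to\infty$ and $A_{l+1}=o(A_l)$, while $\|\Psi_l(\sigma)\|_{L^\infty}$ is bounded above and below. So the cases exclude each other and are not affected by the cut-off, which changes the solutions by bounded functions. The theorem follows from Lemma \ref{lemcorr} and the three propositions.\fin

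{\it Proof of Theorem \ref{th1}}: By (iv), choose for each $\beta_1\in\R$ a solution $U_{\beta_1}\in\U_k$ with center $\beta_1$. For $l=2,\dots,km$, use Theorem \ref{th3} to choose $U_{\beta_1\dots\beta_l}$ such that
\begin{equation}\label{tower}
U_{\beta_1\dots\beta_l}-U_{\beta_1\dots\beta_{l-1}}=A_l(\beta_l\Psi_l+o(1)),
\end{equation}
with $U_{\beta_1\dots\beta_l}=U_{\beta_1\dots\beta_{l-1}}$ if $\beta_l=0$. The functions $A_l$ are explicit for $l\le k$ and depend only on $\beta_1,\dots,\beta_k$ for $l>k$.

Given $U\in\U_k$, let $\beta_1$ be its center. Suppose that $U-U_{\beta_1\dots\beta_{l-1}}$ has no type of index less than $l$. By Theorem \ref{th3}, it equals $A_l(\beta_l\Psi_l+o(1))$ for some $\beta_l\in\R$. By \eqref{tower}, $U-U_{\beta_1\dots\beta_l}=o(A_l)$, so this difference has no type of index at most $l$. For $l=km$, only case (i) of Theorem \ref{th3} remains, and this is \eqref{new}.

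If $\beta$ and $\beta'$ first differ at an index $l\ge2$, then $U_\beta-U_{\beta'}=A_l((\beta_l-\beta_l')\Psi_l+o(1))$ is unbounded. If $l=1$, the difference is unbounded by (c).\fin

{\it Proof of Corollary \ref{cor2}}: Let $\beta$ consist of the first $k$ parameters of $U$, and let $z=U-U_{(\beta,0,\dots,0)}$. By Theorem \ref{th3} and \eqref{NX}, $|z|\le C|t|^{-\gamma}$ for all $\gamma>\max(\alpha-1,0)$, and both solutions are $O(|t|^{-\alpha-\epsilon})$ for all $\epsilon>0$. Differentiating \eqref{dal}, we get $|\partial_{x_\pm}z|\le g(x_\pm)+C|t|^{-1-\gamma}$ for the same values of $\gamma$, with $g\in L^2$. The norm in the statement is at most $C|t|^\alpha(\|z\|_{L^\infty}+|t|^{1/2}\|\partial_{t,x}z\|_{L^2})\le C|t|^{\alpha-\gamma}$, the norms being taken on $\{|x|<|t|\}$. For uniqueness, note that the $w^\beta$ with different $\beta$ are not exponentially close, by \eqref{tower} or (c). If $p<3$, then $m\ge2$, and a difference of type $(2,1)$ has size $e^{-s+o(s)}$ in similarity variables near the solitons. This proves the last assertion.\fin

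\section{Linear estimates near a sum of solitons}\label{sec3}

\subsection{Interaction estimates}

Let $h(\sigma)=\sigma^{-\p/2}\sqrt{\log\sigma}$. For a fixed large $C_0$, define the convex set
\[
\OO_\sigma=\{(\zeta,q)\in\R^k\times\E\;|\;|\zeta-\bar\zeta(\sigma)|\le C_0,\ \|q\|\le C_0h(\sigma)\}.
\]
Let $\Omega_i$ be the interval of points which are closer to $\zeta_i$ than to the other $\zeta_j$. If $|\zeta-\bar\zeta(\sigma)|\le C_0$, $i\ne j$ and $\gamma>0$, then by \eqref{zbar}
\begin{equation}\label{QQ}
Q_j\le C\sigma^{-1/2}\mbox{ on }\Omega_i,\qquad Q_iQ_j\le C\sigma^{-|i-j|},\qquad\int(Q_iQ_j)^\gamma\le C\sigma^{-\gamma|i-j|}\log\sigma .
\end{equation}

\begin{lem}[Interaction of the solitons]\label{lemint}
Let $(\zeta,q)\in\OO_\sigma$, $v=K_\zeta+q_1$, $1\le n\le m$ and $i\ne j$. Then
\begin{gather}
\Big\|f(K_\zeta)-\sum_le_lf(Q_l)\Big\|_{L^2}\le Ch(\sigma),\qquad\|f'(v)-W_\zeta\|_{L^\infty}\le\sigma^{-\delta},\label{int1}\\
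\|(f'(v)-V_i)\phi_{n,i}\|_{L^2}\le\sigma^{-\theta_n/2-\delta},\label{int2}\\
\la(f'(v)-V_i)\phi_{n,i},\phi_{n,j}\ra=(-1)^n2\nu_na_n^2e^{-\nu_n|\zeta_i-\zeta_j|}+O(\sigma^{-\theta_n-\delta}).\label{int3}
\end{gather}
\end{lem}
{\it Proof}: On $\Omega_i$, the first function in \eqref{int1} is bounded by $CQ_i^{p-1}\sum_{l\ne i}Q_l\le C\sum_{l\ne i}(Q_iQ_l)^{\p/2}$, and the second by $C|q_1|^{\p-1}+C\sum_{l\ne i}Q_l^{\p-1}$. Thus \eqref{int1} follows from \eqref{QQ}.

We drop the index $n$. We have $|\phi_i|\le CQ_i^\theta$ with $0<\theta\le1$, and
\[
|f'(v)-V_i|\le C\sum_{r\in\{|q_1|\}\cup\{Q_l\,|\,l\ne i\}}\ \min_{\p-1\le\gamma\le1}Q_i^{\p-1-\gamma}r^\gamma .
\]
For $r=|q_1|$ take $\gamma=\max(\theta,\p-1)$. The contribution to \eqref{int2} is $O(h^\theta)$. For $r=Q_l$ take $\gamma=\max(\frac{\theta+\p-1}2,\p-1)$. After multiplication by $Q_i^\theta$, this term is at most $C(Q_iQ_l)^{(\theta+\min(\theta,\p-1))/2}$. Using \eqref{QQ}, we get \eqref{int2}.

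If $|i-j|\ge2$, \eqref{int3} follows from \eqref{QQ}. If $|i-j|=1$, write $f'(v)-V_i=V_j+(f'(v)-W_\zeta)+\sum_{l\ne i,j}V_l$. The product $|\phi_i\phi_j|$ is $O(\sigma^{-\theta})$ between $\zeta_i$ and $\zeta_j$ and decays exponentially outside. So only $V_j$ contributes more than $O(\sigma^{-\theta-\delta})$. With $L=|\zeta_i-\zeta_j|$, we have $\phi(\xi-L)=(-1)^nae^{\nu(\xi-L)}+O(e^{(\nu+1)(\xi-L)})$ for all $\xi$, and
\[
\int V_0\phi\,e^{\nu\xi}d\xi=\int(\nu^2\phi-\phi'')e^{\nu\xi}d\xi=\big[(\nu\phi-\phi')e^{\nu\xi}\big]_{-\infty}^{+\infty}=2\nu a .
\]
By parity, this gives \eqref{int3}.\fin

\subsection{A weighted estimate}

Let $\zeta(\sigma)$ be of class $C^1$ and let $V(\sigma,\xi)$ be a potential, with
\begin{equation}\label{adm}
|\zeta-\bar\zeta|+\sigma|\zeta'|\le C,\qquad\|V(\sigma)-W_{\zeta(\sigma)}\|_{L^\infty}\le\sigma^{-\delta}.
\end{equation}
We study the system
\begin{equation}\label{lin}
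\ps Z=(z_2,\ \px^2z_1+Vz_1)+F,\qquad Z=(z_1,z_2)\in\E,\quad F\in\E .
\end{equation}
For $0\le n\le m$ and $1\le i\le k$, put
\[
\Phi^\pm_{n,i}=(\phi_{n,i},\pm\nu_n\phi_{n,i}),\qquad b^\pm_{n,i}=\frac1{2\nu_n}\la\nu_nz_1\pm z_2,\phi_{n,i}\ra,\qquad Z^c=Z-\sum_{n,i,\pm}b^\pm_{n,i}\Phi^\pm_{n,i},
\]
and $b_n=(b^+_{n,i})_i\in\R^k$. Given an interval $I=[\gamma_-,\gamma_+]\subset(0,\infty)$, let
\[
b^>=(b_n)_{\nu_n>\gamma_+},\qquad b^==(b_n)_{\nu_n\in I},\qquad Z^<=\|Z^c\|+|b^-|+\sum_{\nu_n<\gamma_-}|b_n| .
\]
Let $g$ be the smallest of $1$, $\gamma_-$ and the distances from $I$ to those $\nu_n$ which are not in $I$.

\begin{lem}[Weighted estimate]\label{lemw}
There are $C,\eta>0$ such that the following holds for large $\sigma_1$ and all $\sigma_2\ge\sigma_1$. If $g\ge\sigma_1^{-\eta}$ and $\omega>0$ is locally Lipschitz with $\omega'/\omega\in I$, then any solution of \eqref{lin} satisfies
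\[
\sup_{[\sigma_1,\sigma_2]}\frac{\|Z\|}\omega\le\frac C{g^2}\Big(\frac{Z^<(\sigma_1)}{\omega(\sigma_1)}+\frac{|b^>(\sigma_2)|}{\omega(\sigma_2)}+\sup_{[\sigma_1,\sigma_2]}\frac{\|F\|+|b^=|}\omega\Big).
\]
\end{lem}
{\it Proof}: Let $\hat H(\sigma)=-\px^2-W_\zeta+\sum_{n,i}\nu_n^2\la\cdot,\phi_{n,i}\ra\phi_{n,i}$. Up to $O(\sigma^{-\delta})$, the $\phi_{n,i}$ are orthonormal eigenfunctions of $-\px^2-V$, and $\hat H\phi_{n,i}=0$. Their time derivatives are $O(1/\sigma)$. Hence, with $r=\sigma^{-\delta}\|Z\|+\|F\|$,
\begin{equation}\label{modes}
(b^\pm_{n,i})'=\pm\nu_nb^\pm_{n,i}+O(r),\qquad\|\ps Z^c-(z^c_2,-\hat Hz_1^c)\|\le Cr .
\end{equation}

We claim that $\la\hat Hy,y\ra\ge-\sigma^{-\delta}\|y\|_{H^1}^2$. Let $y_i$ be the continuous function equal to $y$ on $\Omega_i$ and locally constant outside. By the spectral theorem and a cut-off at infinity,
\[
\int(y_i'^2-V_iy_i^2)+\sum_n\nu_n^2\la y_i,\phi_{n,i}\ra^2\ge0 .
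\]
Since $V_i$ and $\phi_{n,i}$ are $O(\sigma^{-\delta})$ in $L^1(\R\setminus\Omega_i)$, summing over $i$ proves the claim. We also have $\la\hat Hy,y\ra\ge\|y'\|_{L^2}^2-C\|y\|_{L^2}^2$.

Take $\eta=\delta/4$ and $\mu=g/C_1$, with $C_1$ large. For a solution of $\ps Y=(y_2,-\hat Hy_1)$, let $E=\|y_2\|_{L^2}^2+\la\hat Hy_1,y_1\ra+\mu^2\|y_1\|_{L^2}^2$. A convex combination of the two lower bounds gives $\|y_2\|_{L^2}^2+\mu^2\|y_1\|_{H^1}^2\le CE$. Therefore
\[
E'=2\mu^2\la y_1,y_2\ra+\la\hat H'y_1,y_1\ra\le C(\mu+\sigma^{-1}\mu^{-2})E\le gE .
\]
So the propagator of this equation from $\sigma'$ to $\sigma\ge\sigma'\ge\sigma_1$ has norm at most $Cg^{-1}e^{g(\sigma-\sigma')/2}$. Now integrate \eqref{modes} backward from $\sigma_2$ for $b^>$, and forward from $\sigma_1$ for the components of $Z^<$. This gives the estimate with $r$ in place of $\|F\|$. The extra term is absorbed, because $Cg^{-2}\sigma_1^{-\delta}\le\frac12$.\fin

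From now on, $g_0=\nu_m/2\in(0,\frac12]$.

\begin{cor}[Control by one level]\label{corw}
There are $C,\epsilon_0>0$ such that the following holds for large $\sigma_1$ and $1\le n\le m$. Let $Z=o(e^{(\nu_n+g_0)\sigma})$ solve \eqref{lin} on $[\sigma_1,\infty)$, with $\|F\|+|b_n|\le\epsilon_0\|Z\|+\omega$ and $|\omega'/\omega-\nu_n|\le g_0$. Then
\[
\|Z(\sigma)\|\le C\omega(\sigma)+Ce^{(\nu_n-g_0)(\sigma-\sigma_1)}\|Z(\sigma_1)\| .
\]
\end{cor}
{\it Proof}: Apply Lemma \ref{lemw} with $I=[\nu_n-g_0,\nu_n+g_0]$ and the weight $\omega+e^{(\nu_n-g_0)(\sigma-\sigma_1)}\|Z(\sigma_1)\|+\epsilon e^{(\nu_n+g_0)\sigma}$. Absorb the term with $\epsilon_0$, let $\sigma_2\to\infty$, then let $\epsilon\to0$.\fin

\section{The motion of the centers}\label{sec4}
This section proves Proposition \ref{pA}. We first derive a Toda system whose error is small in $C^1$. We then use it to classify differences and to construct them.

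\subsection{Modulation}

Let $u$ be a multi-soliton, $\vec v=e^{-\alpha\sigma}(u,\ps u)$ and $\vec K_\zeta=(K_\zeta,\alpha K_\zeta)$. For a $C^1$ curve $\zeta(\sigma)$, write $\vec v=\vec K_\zeta+q$ and $R(\zeta,q_1)=f(K_\zeta+q_1)-\sum_je_jf(Q_j)$. Then
\begin{equation}\label{eqq}
(\ps+\alpha)q=\big(q_2,\ \px^2q_1+R(\zeta,q_1)+e^{-\alpha\sigma}S\big)+\sum_je_j\zeta_j'(Q_j',\alpha Q_j').
\end{equation}
First take $\zeta=\zeta^*$. By (c) and \eqref{int1}, $\|R\|_{L^2}\le o(1)(1+\|q\|)$. The free wave group has norm $O(1+r)$ on $\E$ at time $r$, so Duhamel's formula and the damping give $\|q\|\to0$. By the implicit function theorem, there is then a $C^1$ curve $\zeta$, unique near $\zeta^*$, such that
\begin{equation}\label{orth}
\la q_2+\alpha q_1,Q_i'\ra=0\quad(1\le i\le k),\qquad|\zeta-\zeta^*|+\|q\|\to0 .
\end{equation}
We use this curve from now on. Differentiating \eqref{orth} and using $Q'''-\alpha^2Q'+V_0Q'=0$, we obtain ${\cal A}\zeta'=\Gamma+O(e^{-\sigma})$, where
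\[
{\cal A}_{ij}=2\alpha e_ie_j\la Q_i',Q_j'\ra-\delta_{ij}e_i\la q_2+\alpha q_1,Q_i''\ra,\qquad\Gamma_i=-e_i\la R(\zeta,q_1)-V_iq_1,Q_i'\ra .
\]
Define the Toda field, the terms with index $0$ or $k+1$ being omitted, and the matrix $M$ by
\[
{\cal T}_i(\zeta)=\frac{a_1^2}\alpha\big(e^{-\alpha(\zeta_i-\zeta_{i-1})}-e^{-\alpha(\zeta_{i+1}-\zeta_i)}\big),\qquad M=-{\rm diag}(e_i)\,J_1\,{\rm diag}(e_i).
\]
Thus $(Md)_i=\frac{(i-1)(k-i+1)}2(d_i-d_{i-1})-\frac{i(k-i)}2(d_{i+1}-d_i)$. The matrix $M$ preserves polynomials in $i$ of degree at most $j-1$, and multiplies their coefficient of degree $j-1$ by $\mu_j=j(j-1)/2$. So its eigenvalues are $\mu_1,\dots,\mu_k$, with unit eigenvectors $E_j=(e_iE^{1,j}_i)_i$, and its kernel is spanned by $(1,\dots,1)$.

\begin{lem}[The Toda system in $C^1$]\label{lemtoda}
(i) On $\OO_\sigma$, the function ${\cal F}(\zeta,q)={\cal A}^{-1}\Gamma$ satisfies
\[
|{\cal F}-{\cal T}|+|\partial_\zeta({\cal F}-{\cal T})|\le\sigma^{-1-\delta},\qquad\|\partial_q{\cal F}\|\le\sigma^{-1/2-\delta}.
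\]
(ii) We have $\alpha c_1=a_1^2$. For any multi-soliton, $\|q\|\le Ch(\sigma)$, $|\zeta'|\le C/\sigma$ and $|\zeta-\zeta^*|\le\sigma^{-\delta}$.
\end{lem}
{\it Proof}: (i) Let $v=K_\zeta+q_1$. The derivative of $\Gamma_i$ in $q_1$ is represented by $-e_i(f'(v)-V_i)Q_i'$, whose $L^2$ norm is at most $\sigma^{-1/2-\delta}$ by \eqref{int2}. For $j\ne i$, \eqref{int3} gives
\begin{equation}\label{dG}
\partial_{\zeta_j}\Gamma_i=e_ie_j\la(f'(v)-V_j)Q_j',Q_i'\ra=2\alpha\|Q'\|_{L^2}^2\,\partial_{\zeta_j}{\cal T}_i+O(\sigma^{-1-\delta}).
\end{equation}
Since $\Gamma_i$ is invariant under simultaneous translation of $\zeta$ and $q_1$, we have $\sum_j\partial_{\zeta_j}\Gamma_i=\partial_{q_1}\Gamma_i[\px q_1]=O(\sigma^{-1-\delta})$. Also $\sum_j\partial_{\zeta_j}{\cal T}_i=0$. So the first and last members of \eqref{dG} are equal for $j=i$ as well.

Now move $q$ to $0$, and then follow the path $\zeta+\bar\zeta(\sigma')-\bar\zeta(\sigma)$, $\sigma'\ge\sigma$, along which $\Gamma$ and ${\cal T}$ tend to $0$. Integrating the derivatives gives $\Gamma=2\alpha\|Q'\|_{L^2}^2{\cal T}+O(\sigma^{-1-\delta})$. Finally, ${\cal A}-2\alpha\|Q'\|_{L^2}^2{\rm Id}$ and $\partial_\zeta{\cal A}$ are $O(\sigma^{-1/2})$, and $\partial_q{\cal A}=O(1)$. This proves (i).

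(ii) By \eqref{int1}, $\|R-W_\zeta q_1\|_{L^2}\le Ch+o(\|q\|)$, and then $|\zeta'|\le Ch+o(\|q\|)$. By \eqref{eqq} and \eqref{orth}, $Z=e^{\alpha\sigma}q$ solves \eqref{lin} with centers $\zeta^*$, $V=W_{\zeta^*}$ and $\|F\|+|b_1|\le Ce^{\alpha\sigma}h+o(\|Z\|)$. Corollary \ref{corw} gives $\|q\|\le Ch$. So $\zeta'={\cal T}(\zeta)+O(\sigma^{-1-\delta})$ by (i).

By \eqref{zbar}, ${\cal T}(\zeta^*)=\frac{a_1^2}{\alpha c_1}\bar\zeta'$. Since $\zeta-\zeta^*\to0$ and $\bar\zeta_1'$ is not integrable, $a_1^2=\alpha c_1$. Then $\partial_\zeta{\cal T}(\zeta^*)=-M/\sigma$, and $y=\zeta-\zeta^*$ satisfies $\sigma y'=-My+O(|y|^2+\sigma^{-\delta})$. As $\sum_i{\cal T}_i=0$ and $y\to0$, we have $\sum_iy_i=O(\sigma^{-\delta})$. On the orthogonal complement of its kernel, $M\ge1$. It follows that $y=O(\sigma^{-\delta})$.\fin

\subsection{Classification}

Let $u$, $\tilde u$ have the same center, and put $d=\tilde\zeta-\zeta$, $r=\tilde q-q$. By Lemma \ref{lemtoda},
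\begin{equation}\label{Ed}
|d'+\sigma^{-1}Md|\le\sigma^{-1-\delta}|d|+\sigma^{-1/2-\delta}\|r\|+Ce^{-\sigma}.
\end{equation}
Subtracting the equations \eqref{eqq}, we see that $e^{\alpha\sigma}r$ solves \eqref{lin} with centers $\zeta$ and $V=W_\zeta$, and that its source $F$ and its component $b_1$ satisfy
\begin{equation}\label{Er}
e^{-\alpha\sigma}(\|F\|+|b_1|)\le\sigma^{-\delta}\|r\|+\sigma^{-1/2-\delta}|d|+Ce^{-\sigma}.
\end{equation}
Indeed, $\partial_{\zeta_j}R=-e_j(f'(v)-V_j)Q_j'$ is estimated by \eqref{int2}, $\partial_{q_1}R-W_\zeta$ by \eqref{int1}, and $d'$ by \eqref{Ed}. Moreover, \eqref{orth} gives $\la r_2+\alpha r_1,Q_i'\ra=O(h|d|)$. We fix $\delta\le\frac12$ in \eqref{Ed} and \eqref{Er} for the rest of this section.

\medskip

{\bf Case 1: $d$ is not $O(\sigma^{-\lambda})$ for all $\lambda$.} Suppose that $d=O(\sigma^{-\lambda})$. By Lemma \ref{lemtoda}, this holds for some $\lambda>0$. Corollary \ref{corw} and \eqref{Er} give $\|r\|=O(\sigma^{-\lambda-1/2})$. Then $d'+Md/\sigma=O(\sigma^{-1-\lambda-\delta})$ by \eqref{Ed}, so
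\[
d=\sum_{\mu_j<\lambda+\delta}\beta_j\sigma^{-\mu_j}E_j+O(\sigma^{-\lambda-\delta}\log\sigma).
\]
If all the $\beta_j$ vanish, we repeat the argument with $\lambda+\delta/2$. After finitely many steps, we get $d=\sigma^{-\mu_j}(\beta_jE_j+o(1))$ with $\beta_j\ne0$, and therefore $\|r\|=O(\sigma^{-\mu_j-1/2})$. Here $j\ge2$, since $d\to0$. Since
\begin{equation}\label{dv}
\tilde v-v=K_{\zeta+d}-K_\zeta+r_1=\|Q'\|_{L^2}\sum_ie_id_i\phi_{1,i}+O(|d|^2+\|r\|),
\end{equation}
the difference $z$ has type $(1,j)$.

\medskip

{\bf Case 2: $d=O(\sigma^{-\lambda})$ for all $\lambda$.} Take $\Lambda$ large and then $\sigma_1$ large. For $0<\epsilon<1$, let $\omega_\epsilon=e^{-g_0\sigma/2}+\epsilon\sigma^{-\Lambda}$, so that $\Lambda/\sigma\le-\omega_\epsilon'/\omega_\epsilon\le g_0/2$ for $\sigma\ge\sigma_1$. The number $Y=\sup_{\sigma\ge\sigma_1}|d|/\omega_\epsilon$ is finite. Corollary \ref{corw} and \eqref{Er} give
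\[
\|r\|\le CY\sigma^{-1/2}\omega_\epsilon+C_1e^{-g_0\sigma},
\]
where $C$ is independent of $\Lambda$, $\sigma_1$, $\epsilon$, and $C_1$ is independent of $\epsilon$. By \eqref{Ed}, with new constants of the same kind, $|d'|\le(CY+C_1)\omega_\epsilon/\sigma\le-(CY+C_1)\omega_\epsilon'/\Lambda$. Integrating from infinity, we get $Y\le(CY+C_1)/\Lambda$. For $\Lambda\ge2C$, this bounds $Y$ independently of $\epsilon$. So $|d|+\|r\|=O(e^{-g_0\sigma/2})$, and $u$, $\tilde u$ are equivalent.

\subsection{Construction}

Fix $u$, $j\ge2$ and $\beta\in\R$. Let $\mu=\mu_j\ge1$ and $\bar d=\beta\sigma^{-\mu}E_j$, and let $P$ be the orthogonal projection on the span of $E_1,\dots,E_j$. On $\R^k\times P\R^k$ we use the norm $|\Xi|_*=\max(|\Xi_1|,|\Xi_2|)$. Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$, and let $\sigma_1$ be large. For $|\Xi^0|_*\le2$, let $\tilde u$ solve the equation in (a), with the same $S$ as $u$ and with the data
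\[
\vec{\tilde v}(\sigma_1)=\vec v(\sigma_1)+\chi(\xi/\sigma_1)\Big(\vec K_{\zeta+d^0}-\vec K_\zeta+\sigma_1^{-\mu-1/2}\sum_i\Xi^0_{1,i}\Phi^+_{0,i}\Big),\qquad d^0=\bar d(\sigma_1)+\sigma_1^{-\mu-\delta/2}\Xi_2^0,
\]
where $\zeta=\zeta(\sigma_1)$. We modulate $\tilde u$ by the orthogonality conditions in \eqref{orth}, define $d$ and $r$ as before, and put
\[
\Xi_1=\sigma^{\mu+1/2}\,b_0[r],\qquad\Xi_2=\sigma^{\mu+\delta/2}P(d-\bar d),
\]
where $b_0[r]$ is the component $b_0$ of $r$. Below, $o(1)$ refers to $\sigma_1\to\infty$. With the trial parameter $\zeta+d^0$, the orthogonality conditions hold at time $\sigma_1$ up to $O(h|d^0|)+o(\sigma_1^{-\mu-1/2})=o(\sigma_1^{-\mu-1/2})$. Hence
\[
d(\sigma_1)=d^0+o(\sigma_1^{-\mu-1/2}),\qquad\|r(\sigma_1)\|\le C\sigma_1^{-\mu-1/2},\qquad\Xi(\sigma_1)=\Xi^0+o(1).
\]

Consider an interval starting at $\sigma_1$ on which $|\Xi|_*\le1$ and $|d|+\|r\|\le(|\beta|+1)\sigma^{-\mu}$. There $(\tilde\zeta,\tilde q)\in\OO_\sigma$, so \eqref{Ed} and \eqref{Er} hold. Lemma \ref{lemw} with $I=[\alpha-g_0,\alpha+g_0]$ and $\omega=e^{\alpha\sigma}\sigma^{-\mu-1/2}$ gives $\|r\|\le C\sigma^{-\mu-1/2}$. Then
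\[
(d-\bar d)'+\sigma^{-1}M(d-\bar d)=O(\sigma^{-1-\mu-\delta}).
\]
Since $\mu_l\ge\mu+1$ for $l>j$, this implies $|d-Pd|\le C\sigma^{-\mu-\delta}$. So the assumed bound on $|d|+\|r\|$ is strictly improved. It therefore holds, and $\tilde u$ exists, up to the first time $\sigma^*\in[\sigma_1,\infty]$ at which $|\Xi|_*\ge1$. Until then, by \eqref{modes} and the last equation,
\[
\Xi_1'=\Xi_1+o(1),\qquad\sigma\Xi_2'=(\mu+\delta/2-M)\Xi_2+o(1).
\]
As $\mu+\delta/2-M\ge\delta/2$ on $P\R^k$, the curve $\Xi$ can only cross $\{|\Xi|_*=1\}$ transversally and outward. If $\sigma^*$ were always finite, $\Xi^0\mapsto\Xi(\sigma^*)$ would be a continuous map on the ball $\{|\Xi^0|_*\le2\}$, with no zero, and equal to $\Xi^0+o(1)$ on the boundary. Brouwer's theorem forbids this. So $\sigma^*=\infty$ for some $\Xi^0$. The corresponding $\tilde u$ is a multi-soliton, and by \eqref{dv}, $\tilde u-u=A_{1,j}(\|Q'\|_{L^2}\beta\Psi_{1,j}+o(1))$ as $\sigma\to\infty$. Proposition \ref{pA} is proved.\fin

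\section{The other bound states}\label{sec5}
This section proves Proposition \ref{pB}. Fix an equivalence class and an element $u^0$ of it, with modulation parameters $\zeta$, and let $V=f'(v^0)$. By Lemma \ref{lemtoda} and \eqref{int1}, condition \eqref{adm} holds. Solutions of \eqref{lin} with $F=0$ are called homogeneous. By convention, $\nu_{m+1}=0$.

\subsection{Growth rates of homogeneous solutions}

Let ${\cal D}_n$ be the span of the functions $\chi(\xi/\sigma_1)\Phi^+_{l,i}(\sigma_1)$, for $0\le l\le n$ and $1\le i\le k$, with $\chi$ as above. Its dimension is $k(n+1)$.

\begin{lem}[Dichotomy]\label{lemdich}
Let $0\le n\le m$ and $\nu_{n+1}<\gamma<\nu_n$. For large $\sigma_1$, with $C$ independent of $\sigma_1$:\\
(i) A homogeneous solution with $Z(\sigma_1)\in{\cal D}_n$ satisfies $\|Z(\sigma)\|\le Ce^{-\gamma(\sigma_2-\sigma)}\sum_{l\le n}|b_l(\sigma_2)|$ whenever $\sigma_1\le\sigma\le\sigma_2$.\\
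(ii) If $Z_0\in\E$ and $F=O(e^{\gamma\sigma})$, then \eqref{lin} has a unique solution $Z=O(e^{\gamma\sigma})$ with $Z(\sigma_1)\in Z_0+{\cal D}_n$. It satisfies $\sup e^{-\gamma\sigma}\|Z\|\le Ce^{-\gamma\sigma_1}\|Z_0\|+C\sup e^{-\gamma\sigma}\|F\|$.
\end{lem}
{\it Proof}: We use Lemma \ref{lemw} with $I=\{\gamma\}$. On ${\cal D}_n$ we have $Z^<(\sigma_1)\le o(1)\|Z(\sigma_1)\|$ as $\sigma_1\to\infty$, and (i) follows. By (i), the map $Z(\sigma_1)\mapsto b^>(\sigma_2)$ is injective on ${\cal D}_n$, hence bijective. So \eqref{lin} has a solution with $Z(\sigma_1)\in Z_0+{\cal D}_n$ and $b^>(\sigma_2)=0$. By Lemma \ref{lemw}, it satisfies the bound in (ii) on $[\sigma_1,\sigma_2]$. Its data stay in a bounded set of a finite-dimensional affine space, so we may let $\sigma_2\to\infty$ along a sequence. Uniqueness follows from (i) with a slightly larger $\gamma$.\fin

By (ii), the homogeneous solutions which are $O(e^{\gamma\sigma})$ form a space of codimension $k(n+1)$, with complement ${\cal D}_n$. These spaces increase with $\gamma$, so they do not depend on $\gamma\in(\nu_{n+1},\nu_n)$. We call this space ${\cal X}_{n+1}$. For $n\ge1$ and a fixed large $\sigma_1$, we thus have ${\cal X}_n={\cal X}_{n+1}\oplus{\cal Y}_n$, where ${\cal Y}_n=\{Z\in{\cal X}_n\,|\,Z(\sigma_1)\in{\cal D}_n\}$ has dimension $k$.

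\begin{lem}[The homogeneous modes]\label{lemmodes}
Let $2\le n\le m$. The space ${\cal Y}_n$ has a basis $(Z_{n,j})_{1\le j\le k}$ such that $Z_{n,j}=A_{n,j}(\sigma)\big(\sum_iE^{n,j}_i\Phi^+_{n,i}+o(1)\big)$ in $\E$, with $A_{n,j}$ as in \eqref{rates}.
\end{lem}
We drop the index $n$ from $\nu$, $\theta$ and $\phi$. Here $\theta<1$ and $p<3$. The proof uses the following claim, which is proved afterwards.

\begin{cl}\label{cldiag}
We have $\la(V-V_i)\phi_i,\phi_i\ra=o(\sigma^{-\theta})$.
\end{cl}
{\it Proof of Lemma \ref{lemmodes}}: Let $Z\in{\cal Y}_n$ and $b=b_n$. For all $\sigma,\tau\ge\sigma_1$,
\begin{equation}\label{two}
\|Z(\sigma)\|\le Ce^{\nu(\sigma-\tau)+g_0|\sigma-\tau|/2}\|Z(\tau)\| .
\end{equation}
For $\sigma\le\tau$ this is Lemma \ref{lemdich} (i). For $\sigma\ge\tau$ it follows from Lemma \ref{lemw} on $[\tau,\sigma_2]$, with $I=\{\nu+g_0/2\}$ and $\sigma_2\to\infty$. Next,
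\begin{equation}\label{eqb}
b_i'=\nu b_i+\frac1{2\nu}\la(V-V_i)\phi_i,z_1\ra+O(\|Z\|/\sigma).
\end{equation}
By \eqref{eqb}, \eqref{int2} and \eqref{QQ}, the remainder $\tilde Z=Z-\sum_ib_i\Phi^+_{n,i}$ solves \eqref{lin} with a source and a component $b_n$ which are both $O(\sigma^{-\theta/2-\delta}\|Z\|)$. Apply Corollary \ref{corw} to $\tilde Z$, taking for $\omega$ the right-hand side of \eqref{two} multiplied by $C\sigma^{-\theta/2-\delta}$. At $\sigma=\tau$, using \eqref{two} again for $\|Z(\sigma_1)\|$, we get $\|\tilde Z(\tau)\|\le C\tau^{-\theta/2-\delta}\|Z(\tau)\|$.

Thus, for large $\sigma$, $\|\tilde Z\|\le C\sigma^{-\theta/2-\delta}|b|$ and $Z\mapsto b(\sigma)$ is an isomorphism from ${\cal Y}_n$ onto $\R^k$. So $b$ solves a linear differential equation with continuous coefficients. Insert $z_1=\sum_jb_j\phi_j+\tilde z_1$ in \eqref{eqb}, and use \eqref{int2}, \eqref{int3}, Claim \ref{cldiag}, \eqref{zbar} and Lemma \ref{lemtoda} (ii). The equation takes the form
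\[
b'=\nu b+\sigma^{-\theta}(J_n+o(1))b .
\]
We now use Perron's theorem (see \cite[Chapter X]{Ha}): if $J$ has distinct real eigenvalues $\lambda_j$ with unit eigenvectors $E^j$, and $B(\tau)\to0$ is continuous, then $\frac{dx}{d\tau}=(J+B(\tau))x$ has a basis of solutions with $x_j/|x_j|\to E^j$ and $\tau^{-1}\log|x_j|\to\lambda_j$. We apply it to $x=e^{-\nu\sigma}b$ with $\tau=\sigma^{1-\theta}/(1-\theta)$, and set $A_{n,j}=e^{\nu\sigma}|x_j|$.\fin

{\it Proof of Claim \ref{cldiag}}: Write $v=v^0$. For $0\le\tau\le1$, the function $v(\cdot+\tau)$ comes from a multi-soliton with the same center and with parameters $\zeta(\cdot+\tau)$. For this pair $d=O(1/\sigma)$. So \eqref{Er} and Corollary \ref{corw} give $\|v(\sigma+\tau)-v(\sigma)\|_{L^\infty}\le C/\sigma$, uniformly in $\tau$. Fix $\sigma$, and let $\bar v$ be the average of $v(\sigma+\tau)$ against a smooth probability density supported in $(0,1)$. Averaging \eqref{kg} and integrating by parts in $\tau$, we get
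\[
\bar v=v(\sigma)+O(1/\sigma),\qquad\bar v''-\alpha^2\bar v+f(\bar v)=O(1/\sigma)\quad\mbox{for }|\xi|\le\sigma/2 .
\]
Define $y_*>0$ by $Q(y_*)=C_1\sigma^{-1/2}$, and let $\varrho(y)=e_i\bar v(\zeta_i+y)-Q(y)$. If $C_1$ is large, \eqref{QQ} gives $|\varrho|\le\sigma^{-1/2}\le Q/2$ on $[-y_*,y_*]$. There, the even part $\varrho_e$ of $\varrho$ satisfies
\[
\varrho_e''-\alpha^2\varrho_e+V_0\varrho_e=O(\sigma^{-1}Q^{\p-2}).
\]
The homogeneous equation has the odd solution $Q'$ and an even solution $\tilde Q$, of size $1/Q$ at infinity. Variation of constants from $y=0$ gives $\varrho_e=c\,\tilde Q+O(1/(\sigma Q))$. Evaluating at $y_*$, we find $c=O(1/\sigma)$. So $|\varrho_e|\le C/(\sigma Q)$.

On the same interval, $(V-V_i)(\zeta_i+y)=f''(Q)\varrho+O(\sigma^{-1}Q^{p-3})$. Since $\phi^2$ is even, this interval contributes at most
\[
\frac C\sigma\int_{|y|\le y_*}Q^{p-3+2\theta}dy\le C\big(\sigma^{-1}+\sigma^{-\theta-\frac{p-1}2}\big)\log\sigma .
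\]
The rest of the line contributes $O(\sigma^{-\theta-\delta})$, by \eqref{int2} and $\|\phi\|_{L^2(|y|>y_*)}\le C\sigma^{-\theta/2}$.\fin

\subsection{Proof of Proposition \ref{pB}}

If $u$ and $\tilde u$ belong to the class, then $Z=(z,\ps z)$ solves \eqref{lin} with $F=(0,{\cal N}(z)+\tilde S-S)$, where
\[
{\cal N}(z)=e^{\alpha\sigma}\big(f(v+e^{-\alpha\sigma}z)-f(v)\big)-Vz .
\]
We have ${\cal N}(0)=0$ and $|\partial_z{\cal N}|\le C|v-v^0+e^{-\alpha\sigma}z|^{\p-1}$. So for each $\gamma_0<\alpha$ there is $\epsilon>0$ such that, for large $\sigma$,
\begin{equation}\label{lip}
|\partial_z{\cal N}|\le e^{-\epsilon\sigma}\quad\mbox{when }|z|\le e^{\gamma_0\sigma}.
\end{equation}

Let $\gamma_*<\alpha$ be the infimum of the $\gamma>0$ such that $Z=O(e^{\gamma\sigma})$. If $\gamma_*=0$, we have \eqref{subexp}. Otherwise, \eqref{lip} gives $F=O(e^{\gamma\sigma})$ for some positive $\gamma<\gamma_*$, which we take different from all the $\nu_l$. By Lemma \ref{lemdich} (ii), $Z$ is a homogeneous solution plus $O(e^{\gamma\sigma})$. This homogeneous solution also has growth exponent $\gamma_*$. So $\gamma_*=\nu_n$ for some $n\ge2$, and the solution belongs to ${\cal X}_n\setminus{\cal X}_{n+1}$. Hence $Z=\sum_j\beta_jZ_{n,j}+O(e^{\gamma'\sigma})$ with $\gamma'<\nu_n$ and some $\beta_j\ne0$. By Lemma \ref{lemmodes} and $\zeta-\zeta^*\to0$, $z$ has type $(n,j)$ for the first such $j$.

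Conversely, fix $u$, $n\ge2$, $j$ and $\beta$. Take $\gamma_0\in(\nu_n,\alpha)$, then $\gamma\in(\nu_{n+1},\nu_n)$ with $\gamma>\nu_n-\epsilon/2$. We look for $Z=\beta Z_{n,j}+Y$, where $Y$ is the solution given by Lemma \ref{lemdich} (ii) for $Z_0=0$ and $F=(0,{\cal N}(z_1))$, starting from a new large time $\sigma_1$. By \eqref{lip}, this defines a contraction of the ball $\{\sup_{\sigma\ge\sigma_1}e^{-\gamma\sigma}\|Y\|\le1\}$. The fixed point has compactly supported data. So $\tilde u=u+z_1$ is a multi-soliton with the same source $S$, and $\tilde u-u$ has type $(n,j)$ with coefficient $\beta$.\fin

\section{Decay of the remainder}\label{sec6}
This section proves Proposition \ref{pC}. The function $z$ solves \eqref{eqz} with $V=\int_0^1f'(v+re^{-\alpha\sigma}z)dr$. By \eqref{subexp}, $V$ is an average of functions $f'(K_\zeta+q_1)$ with $\|q_1\|_{H^1}\le Ch$, where $\zeta$ denotes the parameters of $u$. So \eqref{adm} holds. We keep the notation $X$, $N$ of Lemma \ref{lemout} and proceed in four steps.

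\medskip

{\bf Step 1: A rough bound.} Apply Lemma \ref{lemw} with $g=\sigma_1^{-\eta}$ and $\omega=e^{g\sigma}$. By \eqref{subexp}, the term at $\sigma_2$ disappears as $\sigma_2\to\infty$. We obtain $1+\|Z(\sigma)\|\le\exp(2\sigma_1^{1-\eta})(1+\|Z(\sigma_1)\|)$ for $\sigma_1\le\sigma\le2\sigma_1$. Iterating over dyadic intervals and using \eqref{NX}, we get
\begin{equation}\label{rough}
N(\tau)\le\exp(C\tau^{1-\eta}).
\end{equation}

\medskip

{\bf Step 2: The solution is nearly stationary between the solitons.} Fix $R\ge0$, and fix $\epsilon>0$ smaller than $\eta$, than $\frac12$ and than the exponent $\delta$ in \eqref{adm}. Given a large $\sigma_1$, write $\ell=\ell(\sigma_1)$, $L=\sigma_1^\epsilon$, $W=W_{\zeta(\sigma_1)}$ and
\[
N_*=N_*(\sigma_1)=\sup\{|z(\sigma,\xi)|\;|\;\sigma_1/2\le\sigma\le\sigma_1+L,\ |\xi|\le\ell\}+\sigma_1^{-R}N(\sigma_1+L).
\]
For $|\sigma-\sigma_1|\le L$ we have $|V-W|\le C/L$, and by \eqref{ray},
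\begin{equation}\label{inc}
|D_\pm z|\le CG(\sigma\pm\xi)+\begin{cases}C\ell N_*&\mbox{if }|\xi|\le\ell,\\ e^{-|\xi|/2}N_*&\mbox{if }\pm\xi\ge\ell.\end{cases}
\end{equation}
The terms with $G$ will be negligible, since $G$ is exponentially small in $L^1$ and $L^2$ on $(\sigma_1/2,\infty)$, while $N_*\ge\sigma_1^{-R}$. Let $\psi$ solve $\psi''+W\psi=0$ with $\psi(\ell)=1$ and $\psi'(\ell)=0$, and let $z_*=z(\sigma_1,\ell)$.

\begin{lem}\label{lemwin}
With an exponent $\delta>0$ independent of $R$,
\[
\|z(\sigma_1)-z_*\psi\|_{L^\infty(-\ell,\ell)}+\|\ps z(\sigma_1)\|_{L^2(-\ell,\ell)}+|z_*\psi'(-\ell)|\le\sigma_1^{-\delta}N_* .
\]
\end{lem}
{\it Proof}: We start with an ODE estimate. If $\omega\in\R$, $\la\omega\ra=(1+\omega^2)^{1/2}$ and $Y''+(\omega^2+W)Y=-\hat F$ on an interval contained in $[-\ell,\ell]$, then for any $\xi_0$ in this interval,
\begin{equation}\label{transfer}
\sup\big(|Y'|+\la\omega\ra|Y|\big)\le\ell^C\big(|Y'(\xi_0)|+\la\omega\ra|Y(\xi_0)|+\|\hat F\|_{L^1}\big).
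\end{equation}
Indeed, let $\varrho(\xi)=(1+\min_i|\xi-\zeta_i|)^{-1}$ and $e=|Y'|^2+(\omega^2+\varrho^2)|Y|^2$. Since $W\le C\varrho^2$ and $|\varrho'|\le\varrho^2$, we have $|e'|\le C\varrho e+2|\hat F|\sqrt e$. As $\int_{-\ell}^\ell\varrho\le C\log\ell$ and $\varrho\ge1/(3\ell)$, Gronwall's lemma gives \eqref{transfer}. In particular, $|\psi|+|\psi'|\le\ell^C$.

Let $y=\chi((\sigma-\sigma_1)/L)z$, where now $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. For $|\xi|\le\ell$, put $F=\ps^2y-\px^2y-Wy$ and $H_\pm=D_\pm y(\cdot,\pm\ell)$. There $|F|\le CL^{-1}(|z|+|\ps z|)$, so \eqref{inc} gives
\[
\|F\|_{L^2(\R\times(-\ell,\ell))}+\|H_\pm\|_{L^2(\R)}\le\ell^CL^{-1/2}N_* .
\]
The Fourier transform $Y(\omega,\xi)$ of $y$ in $\sigma$ satisfies the ODE above, with $i\omega Y\pm Y'=\hat H_\pm$ at $\xi=\pm\ell$. Let $D(\omega)=\|\hat F\|_{L^1(-\ell,\ell)}+|\hat H_+|+|\hat H_-|$, so that $\|D\|_{L^2}\le\ell^CL^{-1/2}N_*$. Integrating $({\rm Im}\,Y'\bar Y)'=-{\rm Im}\,\hat F\bar Y$ and using \eqref{transfer}, we get
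\[
|\omega|\big(|Y(\ell)|^2+|Y(-\ell)|^2\big)\le D\sup|Y|\le\ell^CD\big(|Y(\ell)|+D/\la\omega\ra\big).
\]
Multiplying by $|\omega|$, we deduce that $|\omega Y(\pm\ell)|+|Y'(\pm\ell)|\le\ell^CD$. It follows that for all $\omega$ and $|\xi|\le\ell$,
\[
\la\omega\ra\big(|Y(\xi)-Y(\ell)\psi(\xi)|+|Y(\ell)\psi'(-\ell)|\big)\le\ell^CD .
\]
For $|\omega|\ge1$, this comes from \eqref{transfer} applied to $Y$. For $|\omega|\le1$, apply \eqref{transfer} to $Y-Y(\ell)\psi$, whose source is $\hat F+\omega^2Y(\ell)\psi$, and use the bound on $Y'(-\ell)$.

By Fourier inversion and the Cauchy--Schwarz inequality, the functions $y-y(\cdot,\ell)\psi$ and $y(\cdot,\ell)\psi'(-\ell)$ are bounded by $\ell^CL^{-1/2}N_*$. By Plancherel's theorem, so is $\|\ps y(\cdot,\ell)\|_{L^2}$. Hence $\tilde z=z-z_*\psi$ and $z_*\psi'(-\ell)$ satisfy the same bound for $|\sigma-\sigma_1|\le2\ell$ and $|\xi|\le\ell$. So does $D_+D_-\tilde z=(V-W)z+W\tilde z$. Integrating this equation along characteristics from $\xi=\pm\ell$, where \eqref{inc} applies, we get the bound on $\ps z(\sigma_1)=\frac12(D_++D_-)\tilde z(\sigma_1)$.\fin

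{\bf Step 3: The zero frequency.} We show that there is a function $I(\sigma)$ such that
\begin{equation}\label{XI}
X\le C|I|+\sigma^{-\delta}N_*,\qquad|I|'\le-\varepsilon(\sigma)\big(|I|/C-\sigma^{-\delta}N_*\big),
\end{equation}
where $\varepsilon(\sigma)>0$ and $\sigma\varepsilon(\sigma)\to\infty$. The solution of $\psi_0''+V_0\psi_0=0$ which tends to $1$ at $+\infty$ is the Legendre function $\psi_0(\xi)=P_{\alpha+1}(\tanh\xi)$. At $-\infty$ it is asymptotically affine, with slope $\frac2\pi\sin\pi(\alpha+1)$.

\medskip

{\it Case 1: $\alpha$ is not an integer.} Any solution of $\varphi''+V_0\varphi=0$ is exponentially close to an affine function $A+B\xi$ at $+\infty$ and to another one $A'+B'\xi$ at $-\infty$. Here $(A',B')={\bf T}(A,B)$ for a fixed matrix ${\bf T}$, and ${\bf T}_{21}\ne0$ is the slope above. By \eqref{transfer}, replacing $W$ by $V_i$ on each $\Omega_i$ changes $\psi$ by $O(\sigma^{-\delta})$ in $C^1$. So $\psi$ enters $\Omega_i$ from the right as $A_i+B_i(\xi-\zeta_i)$, where, up to $O(\sigma^{-\delta})$,
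\[
(A_k,B_k)=(1,0),\qquad(A_i',B_i')={\bf T}(A_i,B_i),\qquad A_{i-1}=A_i'-(\zeta_i-\zeta_{i-1})B_i',\qquad B_{i-1}=B_i' .
\]
By descending induction, $|A_i|$ is of order $(\log\sigma)^{k-i}$ and $B_i=O(|A_i|/\log\sigma)$. So $|\psi'(-\ell)|$ is of order $(\log\sigma)^{k-1}$, hence at least $1$. Lemma \ref{lemwin} gives \eqref{XI} with $I=0$.

\medskip

{\it Case 2: $\alpha$ is an integer.} Then $p=3$ or $p\le2$. The function $\psi_0$ is a polynomial in $\tanh\xi$, with limits $\pm1$ and $|\psi_0'|\le Ce^{-2|\xi|}$. Let
\[
\Theta(\sigma,\xi)=\prod_i\psi_0(\xi-\zeta_i(\sigma)),\qquad I(\sigma)=\int\Theta\,\ps z\,d\xi,\qquad
\varepsilon(\sigma)=\begin{cases}\sigma^{-1}\log\sigma&\mbox{if }p=3,\\ \sigma^{-1/\alpha}&\mbox{if }p\le2.\end{cases}
\]
The function $\px^2\Theta+W_\zeta\Theta$ is a sum of terms containing a product $\psi_0'(\xi-\zeta_i)\psi_0'(\xi-\zeta_j)$ with $i\ne j$. So its $L^1$ norm is $O(\sigma^{-2/\alpha}\log\sigma)=o(\varepsilon)$. By \eqref{transfer}, $\psi-\Theta=O(\sigma^{-\delta})$ on $[-\ell,\ell]$. We claim that
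\begin{equation}\label{sign}
\int_{-\ell}^\ell\Theta\,(\px^2\Theta+V\Theta)\le-\varepsilon/C,\qquad\int_{-\ell}^\ell|\px^2\Theta+V\Theta|\le C\ell\varepsilon .
\end{equation}
First, $V-f'(K_\zeta)=o(\varepsilon)$ in $L^1(-\ell,\ell)$. Indeed, its norm is $O(h)$ if $p=3$, and $O(\ell h^{p-1})$ if $p\le2$. It remains to look at $f'(K_\zeta)-W_\zeta$. If $p=3$, this function equals $6\sum_{i<j}e_ie_jQ_iQ_j$. The terms with $j=i+1$ are negative and have integrals of order $\sigma^{-1}\log\sigma$, with or without the factor $\Theta^2$. The other terms are smaller. If $p\le2$, it equals $p(|K_\zeta|^{p-1}-\sum_iQ_i^{p-1})$, which lies in $[-C\varepsilon,0]$ by subadditivity and \eqref{QQ}. Since $e_1e_2=-1$, it is at most $-p\min(Q_1,Q_2)^{p-1}$. This is at most $-\varepsilon/C$ on a unit interval around $\frac{\zeta_1+\zeta_2}2$, where $\Theta^2\to1$. So \eqref{sign} holds.

For $\pm\xi\ge\ell$, write $\ps z=D_\pm z\mp\px z$, integrate by parts and use \eqref{inc}. For $|\xi|\le\ell$, use Lemma \ref{lemwin}. We obtain
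\[
I=(z\Theta)(\ell)+(z\Theta)(-\ell)+O(\sigma^{-\delta}N_*)=2z_*+O(\sigma^{-\delta}N_*),\qquad\int\ps\Theta\,\ps z=O(\sigma^{-1-\delta}N_*).
\]
In particular, $z=\frac I2\Theta+O(\sigma^{-\delta}N_*)$ on $[-\ell,\ell]$, which is the first part of \eqref{XI}. By \eqref{eqz},
\[
I'=\int z(\px^2\Theta+V\Theta)+\int\ps\Theta\,\ps z+\int S\Theta=\frac I2\int_{-\ell}^\ell\Theta(\px^2\Theta+V\Theta)+O(\varepsilon\sigma^{-\delta}N_*).
\]
With \eqref{sign}, this gives the second part.

\medskip

{\bf Step 4: Conclusion.} Take $R=0$, so that $N_*(\sigma)\le2N(\sigma+\sigma^\epsilon)$. Since $N$ is nondecreasing, \eqref{XI} gives, for a large $\sigma_1$ and all $\sigma\ge\sigma_1$,
\[
X(\sigma)\le C|I(\sigma_1)|+C\sigma_1^{-\delta}N(\sigma+\sigma^\epsilon).
\]
Fix $\sigma_1$ large enough. By \eqref{NX}, there is $C_2$ such that $N(\tau)\le C_2+\frac14N(\tau+2\tau^\epsilon)$ for large $\tau$. If $N$ were unbounded, we would have $N(\tau+2\tau^\epsilon)\ge2N(\tau)$ for all large $\tau$, and so $N(\tau)\ge\exp(\tau^{1-\epsilon}/C)$. This contradicts \eqref{rough}, because $\epsilon<\eta$. Hence $z$ is bounded.

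Suppose now that $|z|\le C(\sigma-|\xi|)^{-R}$ for large $\sigma-|\xi|$, for some $R\ge0$. With this value of $R$, $N_*(\sigma)\le C\sigma^{-R}$. Since $\sigma\varepsilon\to\infty$, a large multiple of $\sigma^{-R-\delta}$ is a supersolution of the differential inequality in \eqref{XI}. Therefore $|I|+X\le C\sigma^{-R-\delta}$. If $\xi>\ell(\sigma)$ and $\sigma-\xi$ is large, integrate \eqref{ray} along the line $\sigma-\xi=$ const, from the point $(\sigma',\ell(\sigma'))$ where it leaves the inner region. As $z$ is bounded, this gives
\[
|z(\sigma,\xi)|\le X(\sigma')+Ce^{-\ell(\sigma')/2},\qquad\sigma'\ge\sigma-\xi .
\]
The case $\xi<-\ell(\sigma)$ is symmetric. So the bound holds with $R+\delta$ in place of $R$, and by induction it holds for every $R$. Proposition \ref{pC} is proved.\fin

\end{document}
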